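\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\e}{{\rm e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\lin}{\operatorname{lin}}

\begin{document}

\title{Description of mixed volumes by finitely many inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The problem of Heine (1938) and Shephard (1960) asks for a complete system of polynomial inequalities between the mixed volumes of $m$ convex bodies in $\R^d$, $d\ge2$. Such systems are known for two bodies and for three bodies in the plane.

We decide for every pair $(d,m)$ whether a description by finitely many polynomial inequalities exists. In the plane it exists for any number of bodies, and it can be computed. In every dimension $d\ge3$ it fails to exist already for three bodies, even if real analytic inequalities are admitted. The reason is a new inequality for mixed volumes which contains an unavoidable logarithm. We write mixed volumes as integrals of a fixed kernel with respect to a product of measures, one for each body, and then work with the measures. We also disprove a conjecture on the areas of the coordinate projections of a convex body in $\R^5$.
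\end{abstract}

\section{Introduction}

We denote by $\cK^d$ the set of non-empty compact convex subsets of $\R^d$ and call its elements convex bodies. For $K_1,\dots,K_m\in\cK^d$ and $x_1,\dots,x_m\ge0$, the volume
$$
V_d(x_1K_1+\dots+x_mK_m)=\sum_{i_1,\dots,i_d=1}^m x_{i_1}\cdots x_{i_d}\,V(K_{i_1},\dots,K_{i_d})
$$
is a form of degree $d$, the {\it volume polynomial} of $K_1,\dots,K_m$. Its coefficients are given by the {\it mixed volumes} of the bodies. Let $\cV(d,m)$ be the set of all these polynomials. It is a closed subset of a space of dimension $\binom{d+m-1}{d}$, by \cite[Theorem 1]{Sh}. Our general reference for convex geometry is \cite{S}.

The {\it Heine--Shephard problem}, also called Alexandrov's problem in \cite{H26}, is to describe $\cV(d,m)$ by polynomial inequalities between the coefficients. The cases $d=1$ and $m=1$ are trivial. For $m=2$, a result of Shephard \cite{Sh} says that $\sum_j\binom dj a_jx_1^jx_2^{d-j}$ is a volume polynomial if and only if the sequence $a_0,\dots,a_d$ is non-negative, has no internal zeros and satisfies the Alexandrov--Fenchel inequalities
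\begin{equation}\label{AF}
a_j^2\ge a_{j-1}a_{j+1},\qquad j=1,\dots,d-1
\end{equation}
(see \cite[Section 2]{H26} for this formulation). The case $(d,m)=(2,3)$ was solved by Heine \cite{He}. In all these cases, $\cV(d,m)$ is the set of Lorentzian polynomials in the sense of \cite{BH}.

For other pairs $(d,m)$ there are further restrictions (see \cite{Me}). In particular, the conjecture of Gurvits \cite{Gu} that every Lorentzian polynomial in three variables is a volume polynomial was refuted by Huh \cite{H22}. Additional inequalities can be found in \cite{AS,HMWX}, and a lattice version of the problem is studied in \cite{GS}. The results closest to ours are due to Averkov and Soprunov \cite{AS}. They consider the {\it pure} mixed areas $V(K_i,K_j)$, $i\ne j$, of $m$ planar bodies, so that the areas are discarded. They determine the range of this vector for $m=4$, and they show that its closure is semialgebraic for every $m$ (\cite[Theorem 7.2]{AS}). For the original problem, all cases other than those of Heine and Shephard are listed as open in \cite{ADRS}.

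Recall that a set is {\it semialgebraic} if it is given by a finite Boolean combination of polynomial inequalities. The larger class of {\it subanalytic} sets contains all sets which are locally given in this way by real analytic inequalities. Our main result determines the pairs $(d,m)$ for which a finite description exists.

\begin{theorem}\label{T1}
The set $\cV(d,m)$ is semialgebraic if and only if $d\le2$ or $m\le2$. If $d\ge3$ and $m\ge3$, then $\cV(d,m)$ is not even subanalytic.
\end{theorem}

The planar part has the following more precise form.

\begin{theorem}\label{T2}
For $K_1,\dots,K_m\in\cK^2$ there are polygons $P_1,\dots,P_m$, each with at most $2(m+1)(m+2)$ vertices, such that
$$
V(P_i,P_j)=V(K_i,K_j)\qquad\text{for all } i,j\in\{1,\dots,m\}.
$$
There is an algorithm which computes, for given $m$, a description of $\cV(2,m)$ by a finite Boolean combination of polynomial inequalities with integer coefficients.
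\end{theorem}

The method has a parallel in the work of Hug and Weil \cite{HW} on a different question, the determination of the intensity of a Boolean model. Their key step is a decomposition of mixed volumes and related functionals, proved in \cite{HRW,HRW2}. A kernel which does not depend on the bodies is integrated against a product of flag measures, each of which depends on one body only. This turns a problem about mixed volumes into a problem about measures.

In general these kernels are signed and unbounded. For two-dimensional bodies in suitable position, we derive a decomposition in which the kernel is bounded and of convolution type. If $K_1,K_2,K_3$ lie in the three coordinate planes of $\R^3$, then $6V(K_1,K_2,K_3)$ differs from its value for the circumscribed rectangles by a sum of eight integrals
\begin{equation}\label{triple}
T(\nu_1,\nu_2,\nu_3):=\iiint \e^{-|s_1+s_2+s_3|}\,\nu_1(ds_1)\,\nu_2(ds_2)\,\nu_3(ds_3).
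\end{equation}
Here $\nu_i$ is a measure on $\R$ which describes one corner of $K_i$. Areas and mixed areas are expressed in the same way by
\begin{equation}\label{double}
E(\nu,\nu'):=\iint \e^{-|s-t|}\,\nu(ds)\,\nu'(dt),\qquad E(\nu):=E(\nu,\nu).
\end{equation}

The two parts of Theorem \ref{T1} reflect a difference between these integrals. Finitely many values of \eqref{double} can always be reproduced by measures with a bounded number of atoms. In contrast, for fixed values $E(\nu_i)$, the integral \eqref{triple} becomes large if the measures are spread over many points. As a result, a certain plane section of $\cV(3,3)$ has a boundary arc of the order $\eta^2\log(1/\eta)$, as $\eta\searrow0$.

The second ingredient of \cite{HW} is that the measures are determined by the mixed volumes with all test bodies. In general this rests on Alesker's approximation theorem, but the case of area measures is classical. We apply this classical fact to a related realization problem. By \cite[Theorem 1.4]{HHMWW}, non-negative numbers $a_{ij}=a_{ji}$ are the areas of the projections of a convex body in $\R^4$ to the six coordinate planes if and only if the matrix $(a_{ij})$, with zero diagonal, has at most one positive eigenvalue. According to \cite[Conjecture 1.7]{H26}, the corresponding condition in $\R^5$ should be that all principal $4\times4$ submatrices have this property. This is not the case.

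\begin{theorem}\label{T3}
Let $a_{ij}=(i-j)^2$ and $a_{i5}=a_{5i}=1$ for $i,j\in\{1,\dots,4\}$, and let $a_{55}=0$. Every principal submatrix of $(a_{ij})$ has at most one positive eigenvalue. However, there is no $K\in\cK^5$ whose projection to $\lin\{e_i,e_j\}$ has area $a_{ij}$ for all $i\ne j$.
\end{theorem}

Section 2 lists the known results which we use, and Section 3 contains the integral representations. Theorem \ref{T2} is proved in Section 4. In Section 5 we treat three bodies in $\R^3$, and in Section 6 we pass to higher dimensions and finish the proof of Theorem \ref{T1}. Some consequences and remaining questions are discussed in Section 7. The last section contains the proof of Theorem \ref{T3}.

\section{Background information}

The standard basis of $\R^d$ is $e_1,\dots,e_d$. We write $h(K,\cdot)$ for the support function of $K$, $w(K,u)$ for its width and $F(K,u)$ for its support set in direction $u\in S^{d-1}$. The area of a body of dimension at most two is $V_2(K)$. Points and segments are counted as polygons.

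The following facts can be found in \cite[Chapters 4 and 5]{S}. In terms of the mixed area measure, we have
\begin{equation}\label{mixedarea}
V(K_1,\dots,K_d)=\frac1d\int_{S^{d-1}}h(K_d,u)\,S(K_1,\dots,K_{d-1},du).
\end{equation}
For $K_1=\dots=K_{d-1}=K$, this measure is the area measure $S_{d-1}(K,\cdot)$, which is weakly continuous in $K$. A body with interior points is the intersection of its supporting halfspaces with outer normals in the support of $S_{d-1}(K,\cdot)$. For a polygon $K\subset\R^2$, the measure $S_1(K,\cdot)$ assigns to each outer edge normal the length of the edge. Every finitely supported measure on $S^1$ with centroid $0$ arises in this way. For polytopes $K,L\subset\R^3$, the measure $S(K,L,\cdot)$ is finitely supported, and its mass at $u$ is the mixed area of $F(K,u)$ and $F(L,u)$.

For a unit vector $u$, and with $v$ denoting the mixed volume in $u^\perp$, the projection formula states that
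\begin{equation}\label{proj}
d\,V([0,u],K_2,\dots,K_d)=v(K_2|u^\perp,\dots,K_d|u^\perp).
\end{equation}
If $K,L\in\cK^3$ and $K\subset u^\perp$, then \eqref{mixedarea} gives
\begin{equation}\label{flat}
3V(K,K,L)=V_2(K)\,w(L,u).
\end{equation}

A mixed volume is positive if and only if its arguments contain segments with linearly independent directions (\cite[Theorem 5.1.8]{S}). Hence, if the volume polynomial $f$ of $K_1,\dots,K_m$ is not zero and $I\subset\{1,\dots,m\}$, then
\begin{equation}\label{dim}
\dim\sum_{i\in I}K_i=\text{total degree of $f$ in the variables $x_i$, $i\in I$}.
\end{equation}
The Alexandrov--Fenchel inequality implies that each matrix of the form
$$
\bigl(V(K_i,K_j,M_1,\dots,M_{d-2})\bigr)_{i,j}
$$
has at most one positive eigenvalue (see \cite[Section 4]{BH}).

We also need a special case of Berwald's inequality \cite{Be}. If $\varphi\ge0$ is a concave function on a convex body $D\subset\R^k$ of volume $1/k!$, then
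\begin{equation}\label{berwald}
\frac{(k+2)!}{2}\int_D\varphi(z)^2\,dz\le\Bigl((k+1)!\int_D\varphi(z)\,dz\Bigr)^2 .
\end{equation}

Finally, we recall two results from real geometry. By the Tarski--Seidenberg theorem, a set defined by polynomial inequalities, Boolean operations and quantifiers over $\R$ is semialgebraic. If the coefficients are integers, a description without quantifiers can be computed (see \cite{BPR}).

The class of subanalytic sets is closed under finite intersections, closures and preimages under affine maps. Bounded subanalytic sets are definable in the polynomially bounded o-minimal structure $\R_{\rm an}$, which has the following consequence (see \cite{DM}). Let $\Sigma\subset\R^2$ be bounded and subanalytic, and suppose that $g(\eta):=\sup\{t:(\eta,t)\in\Sigma\}$ is positive for all small $\eta>0$. Then there are $a>0$ and a rational number $\rho$ with
\begin{equation}\label{power}
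\lim_{\eta\searrow0}\eta^{-\rho}g(\eta)=a .
\end{equation}

\section{Integral representations}

For $K\in\cK^2$, let $R(K)$ be the smallest rectangle with sides parallel to the axes which contains $K$. Its side lengths are $p(K):=w(K,e_1)$ and $q(K):=w(K,e_2)$. For $\varepsilon=(\varepsilon_1,\varepsilon_2)\in\{-1,1\}^2$, we put
$$
C_\varepsilon:=\{u\in S^1:\varepsilon_1u_1>0,\ \varepsilon_2u_2>0\}
$$
and define a finite Borel measure on $\R$, the {\it corner measure}, by
$$
\nu_\varepsilon(K,\cdot):=\int_{C_\varepsilon}{\bf 1}\bigl\{\tfrac12\log|u_2/u_1|\in\cdot\bigr\}\sqrt{|u_1u_2|}\;S_1(K,du).
$$
If $K$ is a polygon, an atom of mass $c$ at $s$ corresponds to an edge with outer normal in $C_\varepsilon$, horizontal extent $c\,\e^{s}$ and vertical extent $c\,\e^{-s}$.

The positive part and the negative part of $u_2$ both have integral $p(K)$ with respect to $S_1(K,\cdot)$, and similarly for $u_1$ and $q(K)$. Therefore the data $p=p(K)$, $q=q(K)$ and $\nu_\varepsilon=\nu_\varepsilon(K,\cdot)$ satisfy
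\begin{equation}\label{fit}
\int\e^{s}\,(\nu_{(1,\sigma)}+\nu_{(-1,\sigma)})(ds)\le p,\qquad
\int\e^{-s}\,(\nu_{(\sigma,1)}+\nu_{(\sigma,-1)})(ds)\le q
\end{equation}
for $\sigma=\pm1$. There are no other restrictions.

\begin{lemma}\label{exist}
Let $p,q\ge0$, and let $\nu_\varepsilon$, $\varepsilon\in\{-1,1\}^2$, be finitely supported measures on $\R$ which satisfy \eqref{fit}. Then there is a polygon $K$ with $p(K)=p$, $q(K)=q$ and corner measures $\nu_\varepsilon$. Its number of vertices exceeds the total number of atoms by at most four.
\end{lemma}

\begin{proof}
The measures $\nu_\varepsilon$ prescribe a finitely supported measure on the four arcs $C_\varepsilon$. At $\sigma e_2$ we add an atom whose mass is the difference of the two sides in the first inequality of \eqref{fit}. At $\sigma e_1$ we do the same with the second inequality. With respect to the resulting measure, both parts of $u_2$ have integral $p$ and both parts of $u_1$ have integral $q$. In particular, its centroid is $0$. Hence it is the area measure of a polygon, and this polygon has the stated properties.
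\end{proof}

In $\R^3$ we read indices modulo 3. The coordinate plane $L_i:=\lin\{e_i,e_{i+1}\}$ is identified with $\R^2$ by means of the ordered basis $(e_i,e_{i+1})$. For convex bodies $K_i\subset L_i$, $i=1,2,3$, we write
$$
p_i:=p(K_i),\quad q_i:=q(K_i),\quad P:=p_1p_2p_3,\quad Q:=q_1q_2q_3 .
$$

\begin{prop}\label{repr}
For $K,L\in\cK^2$, we have
\begin{equation}\label{rep2}
2V(K,L)=p(K)q(L)+q(K)p(L)-\sum_{\varepsilon\in\{-1,1\}^2}E\bigl(\nu_\varepsilon(K,\cdot),\nu_\varepsilon(L,\cdot)\bigr).
\end{equation}
For convex bodies $K_i\subset L_i$, and with $\nu_i^\varepsilon:=\nu_{(\varepsilon_i,\varepsilon_{i+1})}(K_i,\cdot)$, we have
\begin{equation}\label{rep3}
6V(K_1,K_2,K_3)=P+Q-\sum_{\varepsilon\in\{-1,1\}^3}T(\nu_1^\varepsilon,\nu_2^\varepsilon,\nu_3^\varepsilon).
\end{equation}
\end{prop}

Formula \eqref{rep2} is a variant of the classical expression for the intersection number of two plane curve germs in terms of their Newton polygons. The corner regions are coconvex sets in the sense of \cite{KT}. We give a direct proof of both formulas.

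\begin{proof}
In terms of area measures, each summand in \eqref{rep3} is the integral of
$$
\min\{|u_1u_1'u_1''|,\ |u_2u_2'u_2''|\}
$$
over a product of three arcs. Extended by zero, this function is continuous on $(S^1)^3$. The same applies to the kernel $\min\{|u_1u_2'|,|u_2u_1'|\}$ of \eqref{rep2}. By weak continuity, we may therefore assume that all bodies are polygons.

Put $g_K:=h(R(K),\cdot)-h(K,\cdot)$. This function vanishes on the coordinate axes. We claim that
\begin{equation}\label{gap}
g_K(\varepsilon_1x,\varepsilon_2y)=\int\min\{x\e^{s},y\e^{-s}\}\,\nu_\varepsilon(K,ds),\qquad x,y\ge0 .
\end{equation}
By reflection, it is enough to consider $\varepsilon=(1,1)$. The edges with normals in $C_\varepsilon$ form a path from the right side to the upper side of $R(K)$. Its steps are $(-a_k,b_k)$, $k=1,\dots,n$, where $a_k/b_k$ is increasing. The point reached after $j$ steps differs from the upper right corner of $R(K)$ by $(\sum_{k\le j}a_k,\sum_{k>j}b_k)$. Hence
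$$
g_K(x,y)=\min_{0\le j\le n}\Bigl(x\sum_{k\le j}a_k+y\sum_{k>j}b_k\Bigr)=\sum_{k=1}^n\min\{xa_k,yb_k\},
$$
which is \eqref{gap}.

By \eqref{proj}, we have $2V(R(K),L)=p(K)q(L)+q(K)p(L)$. By \eqref{mixedarea}, this exceeds $2V(K,L)$ by $\int g_K(u)\,S_1(L,du)$. A vector $u\in C_\varepsilon$ equals $\sqrt{|u_1u_2|}\,(\varepsilon_1\e^{-t},\varepsilon_2\e^{t})$ with $t=\frac12\log|u_2/u_1|$. Thus \eqref{gap} yields \eqref{rep2}.

For the second formula, we note that $R(K_3)$ is a translate of $p_3[0,e_3]+q_3[0,e_1]$. The projections $K_2|e_3^\perp$ and $K_1|e_1^\perp$ are segments parallel to $e_2$, of lengths $p_2$ and $q_1$. Hence \eqref{proj} gives $6V(K_1,K_2,R(K_3))=P+Q$, and \eqref{mixedarea} shows that
\begin{equation}\label{diff}
P+Q-6V(K_1,K_2,K_3)=2\int_{S^2}g_{K_3}(u_3,u_1)\,S(K_1,K_2,du).
\end{equation}
The integrand vanishes if $u_1u_3=0$. If $u_1u_3\ne0$ and $u_2=0$, then $F(K_1,u)$ and $F(K_2,u)$ lie in lines parallel to $e_2$, so that $u$ carries no mass. It remains to consider the open octants, and by reflection only the positive one, $\varepsilon=(1,1,1)$.

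There, $u$ carries mass only if both support sets are edges. Let $\nu_1^\varepsilon$ and $\nu_2^\varepsilon$ have atoms of masses $c_1,c_2$ at $s_1,s_2$. The corresponding edge vectors are $c_1(\e^{s_1},-\e^{-s_1},0)$ and $c_2(0,\e^{s_2},-\e^{-s_2})$, and their vector product is
$$
z=c_1c_2\,(\e^{-s_1-s_2},\e^{s_1-s_2},\e^{s_1+s_2}).
$$
So each such pair of edges belongs to exactly one unit vector of the positive octant, namely $z/\|z\|$, and the mass at this vector is $\|z\|/2$. By \eqref{gap}, its contribution to \eqref{diff} is
$$
g_{K_3}(z_3,z_1)=c_1c_2\int\e^{-|s_1+s_2+s_3|}\,\nu_3^\varepsilon(ds_3).
$$
Summation over all pairs and all octants gives \eqref{rep3}.
\end{proof}

The case $K=L$ of \eqref{rep2} reads
\begin{equation}\label{area}
\sum_\varepsilon E\bigl(\nu_\varepsilon(K,\cdot)\bigr)=2\bigl(p(K)q(K)-V_2(K)\bigr).
\end{equation}

We also need a second description of $E$. With a finite measure $\nu$ on $\R$ we associate the non-increasing function
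$$
N_\nu(\tau):=\int\e^{-s}\,{\bf 1}\{\e^{2s}>\tau\}\,\nu(ds),\qquad\tau>0 .
$$
Then $N_\nu(0+)=\int\e^{-s}\,\nu(ds)$, and Fubini's theorem gives
\begin{equation}\label{N}
\int_0^\infty N_\nu(\tau)\,d\tau=\int\e^{s}\,\nu(ds),\qquad
\int_0^\infty N_\nu(\tau)N_{\nu'}(\tau)\,d\tau=E(\nu,\nu').
\end{equation}
In particular, $E(\nu,\nu')^2\le E(\nu)E(\nu')$. The finitely supported measures correspond bijectively to the non-increasing, right-continuous step functions with finitely many jumps and bounded support. The atoms correspond to the jumps.

\section{The planar case}

A pure mixed area is linear in each body, so the bodies can be simplified one at a time. This is no longer possible if the areas have to be preserved. However, by \eqref{N}, all areas and mixed areas depend linearly on one common object, the image of Lebesgue measure under a monotone vector function. To this measure we apply Carath\'eodory's theorem, as is usual for truncated moment problems (compare \cite{Ri}).

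\begin{proof}[Proof of Theorem \ref{T2}]
First let $K_1,\dots,K_m$ be polygons. We fix $\varepsilon$ and put $\nu_i:=\nu_\varepsilon(K_i,\cdot)$. The vector function $(N_{\nu_1},\dots,N_{\nu_m})$ takes values $z_1,\dots,z_n\in\R^m$ on consecutive intervals of lengths $l_1,\dots,l_n$, and it vanishes afterwards. In each coordinate we have $z_1\ge\dots\ge z_n\ge0$.

The pairs $(z_k,z_k\otimes z_k)$, consisting of a vector and a symmetric matrix, lie in a space of dimension $D:=m(m+3)/2$. By Carath\'eodory's theorem for cones, there are $l_1',\dots,l_n'\ge0$, at most $D$ of them positive, with
$$
\sum_{k=1}^nl_k'\,(z_k,z_k\otimes z_k)=\sum_{k=1}^nl_k\,(z_k,z_k\otimes z_k).
$$
Consider the right-continuous function which takes the values $z_1,\dots,z_n$, in the same order, on consecutive intervals of lengths $l_1',\dots,l_n'$, and which vanishes afterwards. Its coordinates are again non-increasing. Hence it equals $(N_{\nu_1'},\dots,N_{\nu_m'})$ for measures $\nu_i'$ with at most $D$ atoms. By \eqref{N},
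$$
E(\nu_i',\nu_j')=E(\nu_i,\nu_j),\qquad \int\e^s\,\nu_i'(ds)=\int\e^s\,\nu_i(ds)
$$
for all $i,j$. Moreover, $N_{\nu_i'}(0+)\le N_{\nu_i}(0+)$, that is,
$$
\int\e^{-s}\,\nu_i'(ds)\le\int\e^{-s}\,\nu_i(ds).
$$

We do this for each of the four values of $\varepsilon$. For every $i$, the new measures satisfy \eqref{fit} with $p(K_i)$ and $q(K_i)$. Lemma \ref{exist} provides a polygon $P_i$ with these data and with at most
$$
n_0:=4D+4=2(m+1)(m+2)
$$
vertices. After a translation, $R(P_i)=R(K_i)$. By \eqref{rep2}, we have $V(P_i,P_j)=V(K_i,K_j)$ for all $i,j$, including $i=j$.

General convex bodies are approximated by polygons, to which we apply this construction. The resulting polygons remain in a bounded set, and each is the convex hull of $n_0$ points. Along a subsequence all these points converge. Since mixed areas are continuous, the limit polygons have the required properties.

It follows that $\cV(2,m)$ is the set of volume polynomials of convex hulls of $m$ lists of $n_0$ points. The graph of the function which assigns to a finite list of points the area of its convex hull has an explicit semialgebraic description over the integers. Indeed, there are finitely many possible cycles of vertices, each is characterized by polynomial sign conditions, and for each the area is a polynomial. Since
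$$
2V(P_i,P_j)=V_2(P_i+P_j)-V_2(P_i)-V_2(P_j),
$$
the same holds for mixed areas. The second assertion now follows by eliminating the $2mn_0$ coordinates of the points with the Tarski--Seidenberg theorem.
\end{proof}

\section{The 3-dimensional case}

For $0<\beta\le1$, we put
$$
\omega(\beta):=\beta\bigl(2+\log(1/\beta)\bigr),
$$
and $\omega(0):=0$. The function $\omega$ is increasing, and $2\beta\le\omega(\beta)\le2$. We start with the inequality which causes the failure of a finite description.

\begin{prop}\label{logineq}
Let $K_i\subset L_i$ be convex bodies of positive area, and let $\beta_i:=1-V_2(K_i)/(p_iq_i)$, $i=1,2,3$. Then
\begin{equation}\label{log}
6V(K_1,K_2,K_3)\ge P+Q-64\sqrt{PQ\,\beta_1\beta_2\,\omega(\beta_3)} .
\end{equation}
\end{prop}

\begin{proof}
We fix $\varepsilon\in\{-1,1\}^3$ and write $\nu_i:=\nu_i^\varepsilon$. By \eqref{area}, we have $E(\nu_i)\le2\beta_ip_iq_i$. For fixed $s_3$, the integral over $s_1,s_2$ in \eqref{triple} equals $E(\nu_1,\tilde\nu_2)$, where $\tilde\nu_2$ is the image of $\nu_2$ under $s\mapsto-s-s_3$. Since $E(\tilde\nu_2)=E(\nu_2)$, the Cauchy--Schwarz inequality gives
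\begin{equation}\label{CS}
T(\nu_1,\nu_2,\nu_3)\le2\sqrt{\beta_1\beta_2\,p_1q_1p_2q_2}\;\nu_3(\R).
\end{equation}

Next we show that
\begin{equation}\label{mass}
\nu_3(\R)\le4\sqrt{p_3q_3\,\omega(\beta_3)} .
\end{equation}
If $\beta_3=0$, then $\nu_3=0$. Let $\beta:=\beta_3>0$. We translate $\nu_3$ by $-\frac12\log(p_3/q_3)$ and divide it by $\sqrt{p_3q_3}$. By \eqref{fit}, the resulting measure $\nu$ satisfies
$$
\int\e^{s}\,\nu(ds)\le1,\qquad\int\e^{-s}\,\nu(ds)\le1,\qquad E(\nu)\le2\beta .
$$
Let $n:=\lceil1+\log(1/\beta)\rceil$, so that $n\beta\le\omega(\beta)$. We divide $I:=[-n/2,n/2)$ into intervals $I_1,\dots,I_n$ of length one. On $I_k\times I_k$ the kernel of $E$ is at least $1/\e$, and therefore
$$
\nu(I)^2\le n\sum_{k=1}^n\nu(I_k)^2\le n\,\e\,E(\nu)\le2\e\,\omega(\beta).
$$
The exponential moments give
$$
\nu(\R\setminus I)\le2\e^{-n/2}\le2\sqrt{\beta/\e}\le\sqrt{2\omega(\beta)/\e}.
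$$
Since $\sqrt{2\e}+\sqrt{2/\e}<4$, this proves \eqref{mass}.

By \eqref{CS} and \eqref{mass}, each of the eight summands in \eqref{rep3} is at most $8\sqrt{PQ\beta_1\beta_2\omega(\beta_3)}$.
\end{proof}

The numbers $p_i,q_i,\beta_i$ are not determined by the volume polynomial. In order to eliminate them, we consider a special family of cubic forms. Let
$$
r:=36,\qquad y_0:=r^2+\frac1r,\qquad\eta_0:=24^{-4}.
$$
For $0<\eta<\eta_0$, $y\in\R$ and $\lambda\ge1$, we define
$$
f_{\eta,y,\lambda}(x):=\sum_{i=1}^3\theta_i\,x_i^2(x_{i+1}+r\,x_{i-1})+y\,x_1x_2x_3,
$$
where
$$
\theta_1:=1,\qquad\theta_2:=1-\eta,\qquad\theta_3:=\lambda(1-\eta).
$$
The form $f_{\eta,y}:=f_{\eta,y,1}$ depends affinely on $(\eta,y)$. The parameter $\lambda$ is only needed in the next section.

\begin{prop}\label{bounds}
There are constants $c_1,c_2>0$ such that the following holds for $0<\eta<\eta_0$.

\smallskip\noindent
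{\rm(a)} If $f_{\eta,y,\lambda}\in\cV(3,3)$ for some $\lambda\ge1$, then $y\ge y_0-c_1\eta^2\log(1/\eta)$.

\smallskip\noindent
{\rm(b)} There is a number $y\le y_0-c_2\eta^2\log(1/\eta)$ with $f_{\eta,y}\in\cV(3,3)$.
\end{prop}

\begin{proof}
(a) Let $f_{\eta,y,\lambda}$ be the volume polynomial of $K_1,K_2,K_3$. By \eqref{dim}, each $K_i$ is two-dimensional. Let $n_i$ be a unit normal of its plane. By \eqref{flat}, the coefficient of $x_i^2x_j$, $i\ne j$, is $V_2(K_i)w(K_j,n_i)$.

Suppose that $n_1,n_2,n_3$ are orthogonal to a common unit vector $z$. Then
$$
w(K_j,n_i)=w(K_j,z\times n_j)\,|\det(z,n_i,n_j)| .
$$
Hence the product of the three coefficients of the monomials $x_i^2x_{i+1}$ equals the corresponding product for the monomials $x_i^2x_{i-1}$. This is impossible, since the two products differ by the factor $r^3$. So the normals are linearly independent. After translations and a volume preserving linear map, we may assume that $K_i\subset L_i$.

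Comparing coefficients, we get
\begin{equation}\label{coeff}
V_2(K_i)\,q_{i+1}=\theta_i,\qquad V_2(K_i)\,p_{i-1}=r\theta_i,\qquad6V(K_1,K_2,K_3)=y .
\end{equation}
Thus $p_i=rq_{i+2}$ and $V_2(K_i)/(p_iq_i)=\theta_i/(rQ)$. With $\alpha:=1/(rQ)$, we obtain
\begin{equation}\label{alpha}
\beta_i=1-\theta_i\alpha,\qquad P+Q=\frac{y_0}{\alpha},\qquad\sqrt{PQ}=\frac6\alpha .
\end{equation}
Put $\beta:=\beta_1=1-\alpha\in[0,1)$ and $\gamma:=\beta_2=\beta+\eta-\beta\eta$. Then $\eta\le\gamma\le\beta+\eta$, and $\beta_3\le\gamma$ because $\lambda\ge1$. Proposition \ref{logineq} now yields
\begin{equation}\label{key}
\alpha(y-y_0)\ge y_0\beta-384\sqrt{\beta\gamma\,\omega(\gamma)} .
\end{equation}

If $\beta\ge\eta$, then $\gamma\le2\beta$, and the square root is at most $2\beta$. Since $y_0>768$, we get $y\ge y_0$.

If $\beta<\eta$, then $\alpha>1/2$ and $\eta\le\gamma\le2\eta$. Hence
$$
\gamma\,\omega(\gamma)\le4\eta^2\bigl(2+\log(1/\eta)\bigr)\le8\eta^2\log(1/\eta).
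$$
Minimizing the quadratic function $t\mapsto y_0t^2-384\,t\sqrt{\gamma\omega(\gamma)}$, we see that the right side of \eqref{key} is at least $-192^2\gamma\omega(\gamma)/y_0$. This proves (a) with $c_1=16\cdot192^2/y_0$.

\medskip\noindent
(b) Let $n:=\lfloor\frac14\log(1/\eta)\rfloor$. Since $\eta<\eta_0$, we have $n\ge3$ and $n\ge\frac18\log(1/\eta)$. Let $\mu$ be the counting measure on $\{-n,\dots,n\}$. Because $\sum_{k\in\mathbb Z}\e^{-|k|}<3$, we have
$$
1\le E(\mu)\le3(2n+1)\le9n .
$$
Each pair $(s_1,s_2)\in\{1,\dots,n\}\times\{-n,\dots,-1\}$ can be completed to a triple in the support of $\mu^3$ with sum zero. Therefore $T(\mu,\mu,\mu)\ge n^2$.

We choose
$$
\beta:=\frac{\eta^2n}{64y_0^2},\qquad\alpha:=1-\beta,\qquad q:=(r\alpha)^{-1/3},\qquad p:=rq .
$$
Then $0<\beta\le\eta$. With $\lambda=1$, we put
$$
\beta_i:=1-\theta_i\alpha,\qquad t_i:=\sqrt{2\beta_i\,pq/E(\mu)} .
$$
Thus $\beta_1=\beta$ and $\eta\le\beta_2=\beta_3\le2\eta$. It follows that
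$$
t_i\int\e^{\pm s}\,\mu(ds)\le\sqrt{4\eta\,pq}\cdot2\e^{n}\le24\,\eta^{1/4}q\le q\le p .
$$
By Lemma \ref{exist}, there is a polygon $K_i\subset L_i$ with $p_i=p$, $q_i=q$ and $\nu_{(1,1)}(K_i,\cdot)=t_i\mu$, whose other corner measures vanish. By \eqref{area}, its area is $\theta_i\alpha pq$. Since $\alpha pq^2=1$, the first two relations in \eqref{coeff} hold. So the volume polynomial of $K_1,K_2,K_3$ is $f_{\eta,y}$ for some $y$, and \eqref{rep3} and \eqref{alpha} give
$$
y=\frac{y_0}{\alpha}-t_1t_2t_3\,T(\mu,\mu,\mu).
$$
Here $y_0/\alpha\le y_0+2y_0\beta$. Using $(pq)^{3/2}=6/\alpha\ge6$, we also find that
$$
t_1t_2t_3\,T(\mu,\mu,\mu)\ge6\Bigl(\frac{2}{9n}\Bigr)^{3/2}\eta\sqrt\beta\;n^2\ge\frac12\,\eta\sqrt{\beta n}.
$$
By the choice of $\beta$, we conclude that
$$
y\le y_0+\frac{\eta^2n}{32y_0}-\frac{\eta^2n}{16y_0}\le y_0-\frac{\eta^2\log(1/\eta)}{256\,y_0},
$$
which is (b).
\end{proof}

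Now suppose that $\cV(3,3)$ is subanalytic. Then so is
\begin{equation}\label{Sigma}
\Sigma:=\{(\eta,t):0<\eta<\eta_0,\ t\ge0,\ f_{\eta,y_0-t}\in\cV(3,3)\}.
\end{equation}
By Proposition \ref{bounds}, this set is bounded, and $g(\eta)=\sup\{t:(\eta,t)\in\Sigma\}$ satisfies
\begin{equation}\label{order}
c_2\,\eta^2\log(1/\eta)\le g(\eta)\le c_1\,\eta^2\log(1/\eta).
\end{equation}
Hence $\eta^{-\rho}g(\eta)$ tends to $0$ for $\rho<2$ and to $\infty$ for $\rho\ge2$. This contradicts \eqref{power} and proves Theorem \ref{T1} for $d=m=3$.

\section{Proof of the general case}

Let $d=3+k$ with $k\ge1$. The dimension has to be raised without adding a fourth body. For this we replace $K_3$ by a cone, and in the opposite direction we replace a body by a Minkowski mean of its sections. Let $\Phi$ be the linear map from cubic forms to forms of degree $d$ which is given by
$$
\Phi(x_1^ax_2^bx_3^j):=\frac{j!}{(j+k)!}\,x_1^ax_2^bx_3^{j+k}.
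$$

\begin{prop}\label{lift}
Let $0<\eta<\eta_0$ and $y\in\R$.

\smallskip\noindent
{\rm(a)} If $f_{\eta,y}\in\cV(3,3)$, then $\Phi f_{\eta,y}\in\cV(d,3)$.

\smallskip\noindent
{\rm(b)} If $\Phi f_{\eta,y}\in\cV(d,3)$, then $f_{\eta,y,\lambda}\in\cV(3,3)$ for some $\lambda\ge1$.
\end{prop}

\begin{proof}
We write $\R^d=\R^3\times\R^k$. For $M\in\cK^d$, let $D$ be its projection to $\R^k$, and let $M_z\subset\R^3$ be its section over $z\in D$. For convex bodies $K_1,K_2\subset\R^3$ and $L:=x_1K_1+x_2K_2$, Fubini's theorem gives
\begin{equation}\label{fubini}
V_d(L+x_3M)=x_3^k\int_DV_3(L+x_3M_z)\,dz .
\end{equation}

(a) Let $f_{\eta,y}$ be the volume polynomial of $K_1,K_2,K_3$, and let $M$ be the convex hull of $K_3\cup\{e_4,\dots,e_d\}$. Then $D$ is the standard simplex, and $M_z=\tau(z)K_3$ with $\tau(z)=1-z_1-\dots-z_k$. Since $\int_D\tau(z)^j\,dz=j!/(j+k)!$, the right side of \eqref{fubini} is $\Phi f_{\eta,y}$.

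(b) Let $\Phi f_{\eta,y}$ be the volume polynomial of $K_1,K_2,M\in\cK^d$. We may assume that all three bodies contain the origin. By \eqref{dim}, the sum $K_1+K_2$ spans a 3-dimensional subspace $U$, and $M$ spans a hyperplane $H$. Since $U+H=\R^d$, the subspace $W:=U\cap H$ is two-dimensional. After a volume preserving linear map, we have $U=\R^3\times\{0\}$ and $H=W\times\R^k$. The projection $D$ of $M$ has interior points. Scaling the two factors of $\R^d$, again with determinant one, we can achieve that $D$ has volume $1/k!$.

We define a convex body $K_3\subset W$ by
$$
h(K_3,\cdot):=(k+1)!\int_Dh(M_z,\cdot)\,dz .
$$
Let $u$ be a unit normal of $W$ in $\R^3$. We write $f_{\eta,y}=F_0+F_1x_3+F_2x_3^2$ with forms $F_j$ in $x_1,x_2$, and we compare the coefficients of $x_3^k$, $x_3^{k+1}$ and $x_3^{k+2}$ in \eqref{fubini}. Using \eqref{mixedarea} and \eqref{flat}, we obtain
\begin{align*}
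F_0&=V_3(L),\\
F_1&=(k+1)!\int_D3V(L,L,M_z)\,dz=3V(L,L,K_3),\\
F_2&=w(L,u)\,\frac{(k+2)!}{2}\int_DV_2(M_z)\,dz .
\end{align*}
The last integral is positive, because $F_2\ne0$. On the other hand, $3V(L,K_3,K_3)=w(L,u)V_2(K_3)$. Therefore the volume polynomial of $K_1,K_2,K_3$ is
$$
F_0+F_1x_3+\lambda F_2x_3^2,\qquad\text{where}\quad
\lambda:=\frac{2V_2(K_3)}{(k+2)!\int_DV_2(M_z)\,dz}.
$$
This is the form $f_{\eta,y,\lambda}$, and it remains to show that $\lambda\ge1$.

The function $\varphi(z):=V_2(M_z)^{1/2}$ is concave on $D$, by the Brunn--Minkowski theorem. The bilinearity of the mixed area $v$ in $W$ and Minkowski's inequality give
$$
V_2(K_3)=\bigl((k+1)!\bigr)^2\int_D\int_Dv(M_z,M_{z'})\,dz\,dz'\ge\Bigl((k+1)!\int_D\varphi(z)\,dz\Bigr)^2 .
$$
Now \eqref{berwald} implies that $\lambda\ge1$.
\end{proof}

We can now finish the proof of Theorem \ref{T1}. In the definition \eqref{Sigma}, we replace the last condition by $\Phi f_{\eta,y_0-t}\in\cV(d,3)$. By Propositions \ref{bounds} and \ref{lift}, the new set is bounded and again satisfies \eqref{order}. Hence $\cV(d,3)$ is not subanalytic.

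For $m\ge3$, the set $\cV(d,3)$ is the intersection of $\cV(d,m)$ with the linear space of forms which do not depend on $x_4,\dots,x_m$. So $\cV(d,m)$ is not subanalytic for any $d,m\ge3$. The remaining sets are semialgebraic. This is trivial if $d=1$ or $m=1$, it follows from Shephard's description \eqref{AF} if $m=2$, and it follows from Theorem \ref{T2} if $d=2$.

\section{Remarks}

We add some comments on the scope of Theorems \ref{T1} and \ref{T2}.

\medskip\noindent
{\bf 1.} Lower-dimensional bodies were used in the proof, but the negative result does not depend on admitting them. For any dense subclass of $\cK^d$, the corresponding set of volume polynomials has closure $\cV(d,m)$. It is therefore not subanalytic if $d,m\ge3$. This applies, for example, to bodies with interior points and to smooth bodies of positive curvature.

\medskip\noindent
{\bf 2.} Each inequality between mixed volumes yields infinitely many others, if it is applied to all Minkowski combinations of the given bodies. The Lorentzian condition arises in this way from the Alexandrov--Fenchel inequality. By the Tarski--Seidenberg theorem, finitely many such families still define a semialgebraic set. Thus, for $d\ge3$, the conjecture of Gurvits cannot be repaired by adding finitely many families of polynomial inequalities.

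\medskip\noindent
{\bf 3.} The range of the pure mixed areas of $m$ planar bodies is a linear image of $\cV(2,m)$. Hence the range itself is semialgebraic, which strengthens the result on its closure in \cite[Theorem 7.2]{AS}. For $d\ge3$, our argument makes essential use of mixed volumes with repeated arguments. It does not decide whether the range of the pure mixed volumes is semialgebraic.

\medskip\noindent
{\bf 4.} Theorem \ref{T2} solves the planar problem by a finite parametrization and an algorithm. It does not provide a short list of inequalities, and we have not carried out the elimination for $m=4$. We also do not claim that the Boolean combination can be taken to be a single conjunction.

\medskip\noindent
{\bf 5.} The results carry over to mean values. Let $X_1,\dots,X_m$ be stationary processes of convex particles in $\R^d$, with locally finite intensity measures, intensities $\gamma_i$ and grain distributions $\mathbb Q_i$. As in \cite{HW}, let $M(X_i)$ be the body with support function $\gamma_i\int h(K,\cdot)\,\mathbb Q_i(dK)$. By \eqref{mixedarea},
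$$
\gamma_{i_1}\cdots\gamma_{i_d}\int\!\cdots\!\int V(K_1,\dots,K_d)\,\mathbb Q_{i_1}(dK_1)\cdots\mathbb Q_{i_d}(dK_d)
$$
equals $V(M(X_{i_1}),\dots,M(X_{i_d}))$. So these mixed densities have the same range as the mixed volumes of $m$ bodies.

\section{Areas of coordinate projections}

The matrix in Theorem \ref{T3} forces equality in five Alexandrov--Fenchel inequalities. Each equality gives a linear relation between mixed volumes with an arbitrary test body, and thus a relation between area measures.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $v_i:=(1,i,i^2)$ for $i\le4$, and let $v_5:=(0,0,1)$. Then $(a_{ij})$ is the Gram matrix of $v_1,\dots,v_5$ for the bilinear form $x_1y_3+x_3y_1-2x_2y_2$. This form has signature $(1,2)$, which proves the first assertion. All determinants $\det(v_i,v_j,v_k)$ with $i<j<k$ are positive. By Cramer's rule, any four of the vectors satisfy a linear relation whose coefficients are non-zero and have alternating signs.

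Suppose that $K\in\cK^5$ has the given projection areas. For $I\subset\{1,\dots,5\}$, let $K_I$ be the projection of $K$ to $\R^I:=\lin\{e_i:i\in I\}$. We fix a set $I$ with four elements and put $B(M,M'):=12V(M,M',K_I,K_I)$ for convex bodies $M,M'\subset\R^I$. Let $Z_i:=[0,e_i]$. If $I=\{i,j,k,l\}$, then \eqref{proj} gives
$$
B(Z_i,Z_j)=a_{kl}=b_ib_ja_{ij},\qquad\text{where}\quad
b_i:=\Bigl(\frac{a_{jk}a_{jl}a_{kl}}{a_{ij}a_{ik}a_{il}}\Bigr)^{1/2}>0 .
$$
Also $B(Z_i,Z_i)=0$. Hence there are non-zero numbers $c_i$, $i\in I$, with alternating signs such that
$$
\sum_{i\in I}c_iB(Z_i,Z_j)=0\qquad\text{for all } j\in I .
$$

Let $M\subset\R^I$ be any convex body. We regard $B$ as a symmetric bilinear form on the space of formal linear combinations of $M$ and the $Z_i$. It has at most one positive eigenvalue, and $B(Z,Z)>0$ for $Z:=\sum_iZ_i$. So $B$ is negative semidefinite on the orthogonal complement of $Z$. The vector $\sum_ic_iZ_i$ lies in this complement and is isotropic. It is therefore orthogonal to the whole space. By \eqref{proj} and \eqref{mixedarea}, this means that
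$$
\sum_{i\in I}c_i\int h(M,u)\,S_2(K_{I\setminus\{i\}},du)=0,
$$
where each area measure is taken in $\R^{I\setminus\{i\}}$. Differences of support functions are dense in the continuous functions on the sphere, and we conclude that
$$
\sum_{i\in I}c_i\,S_2(K_{I\setminus\{i\}},\cdot)=0 .
$$

Now let $i,j,k,l$ be the elements of $I$ in cyclic order. Since the signs alternate, $S_2(K_{\{j,k,l\}},\cdot)$ is dominated by a positive combination of $S_2(K_{\{i,k,l\}},\cdot)$ and $S_2(K_{\{i,j,k\}},\cdot)$. Hence
\begin{equation}\label{supp}
\operatorname{supp}S_2(K_{\{j,k,l\}},\cdot)\subset\R^{\{j,k\}}\cup\R^{\{k,l\}} .
\end{equation}

We read indices modulo 5 and apply \eqref{supp} twice to the triple $J=\{n,n+1,n+3\}$. For $i=n+2$ we have $k=n$, and for $i=n+4$ we have $k=n+1$. Intersecting the two inclusions, we get
$$
\operatorname{supp}S_2(K_J,\cdot)\subset\R^{\{n,n+1\}}\cup\R^{\{n+3\}} .
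$$
The body $K_J$ has dimension at least two. If its dimension were two, its normal would belong to this support, and then $a_{n,n+1}=0$ or $a_{n,n+3}=0$. So $K_J$ has interior points, and the inclusion shows that
$$
K_J=K_{\{n,n+1\}}\times K_{\{n+3\}} .
$$
In particular, each $K_{\{n,n+3\}}$ is a rectangle with sides parallel to the axes. For the widths $w_i:=w(K,e_i)$, this yields
$$
w_1w_4=9,\quad w_2w_5=1,\quad w_1w_3=4,\quad w_2w_4=4,\quad w_3w_5=1 .
$$
It follows that $w_1=w_4=3$ and $w_5=3/4$.

For $i\in\{1,4\}$, let $A_i^\pm$ be the interval of values which the fifth coordinate takes on $F(K,\pm e_i)$. The four vertices of the rectangle $K_{\{1,4\}}$ are images of points of $K$. Therefore each of $A_1^+,A_1^-$ meets each of $A_4^+,A_4^-$. If $A_1^+$ and $A_1^-$ are disjoint, then a point between them belongs to $A_4^+\cap A_4^-$. Thus $A_i^+\cap A_i^-\ne\emptyset$ for at least one $i\in\{1,4\}$.

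For this $i$, the projection $K_{\{i,5\}}$ contains a segment of length $w_i$ parallel to $e_i$. Its area is then at least $w_iw_5/2=9/8$. This contradicts $a_{i5}=1$.
\end{proof}

\end{document}
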